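\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nb}{\nabla}
\newcommand{\vF}{\vec{F}}
\newcommand{\vH}{\vec{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bS}{\overline{\Sigma}}

\begin{document}
\title[Self-shrinkers of genus zero]{A Bernstein type classification of
low entropy self-shrinkers of genus zero in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colding and Minicozzi conjectured that, in every codimension, the
self-shrinking surfaces of lowest entropy are the plane, the round sphere and
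the round cylinder. We prove this for surfaces of genus zero, compact or not.
In particular we obtain a Bernstein theorem for graphs over $\R^2$ in any
codimension, with an entropy bound in place of conditions on the slope or the
Jacobian. It also follows that the round sphere has the least entropy among
all immersed two-spheres in $\R^N$, and that a two-sphere in $\R^4$ whose
entropy does not exceed that of the cylinder is unknotted. The proof combines
a Lieb--Thirring inequality with a count of nodal domains, which at infinity
rests on a four-vertex property of the asymptotic cone.
\end{abstract}

\maketitle

\section{Introduction}
In this paper a \emph{self-shrinker} is a smooth, connected, properly immersed
surface $\Sigma$ in $\R^N$, without boundary, whose position vector $\vF$ and
mean curvature vector $\vH$ are related by
\begin{equation}\label{eq:shr}
\vH+\tfrac12\vF^{\perp}=0.
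\end{equation}
Equivalently, the surfaces $\Sigma_t=\sqrt{-t}\,\Sigma$, $t<0$, move by mean
curvature. By Huisken's monotonicity formula \cite{Hu} such solutions model
the singularities of the flow. Which models can occur is restricted by the
\emph{entropy} of Colding and Minicozzi \cite{CM12},
\[
\lambda(M)=\sup_{y\in\R^N,\ \tau>0}\ \frac1{4\pi\tau}\int_M
e^{-|\vF-y|^2/4\tau},
\]
which does not increase along the flow. A plane has entropy $1$. The round
sphere and the round cylinder have entropies
\[
\Lambda_2=4/e=1.4715\ldots\qquad\text{and}\qquad
\Lambda_1=\sqrt{2\pi/e}=1.5203\ldots
\]
respectively. A properly immersed surface of entropy less than $2$ is embedded.

\subsection{Motivation}
For surfaces in $\R^3$ there are three basic rigidity theorems.
\begin{enumerate}
\item A self-shrinker which is an entire graph is a plane (L.~Wang \cite{WL}).
\item An embedded self-shrinker of genus zero is a plane, a round sphere or a
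round cylinder (Brendle \cite{Br}).
\item A self-shrinker of entropy at most $\Lambda_1$ is one of the same three
surfaces (Bernstein--Wang \cite{BW17}, after \cite{CIMW,BW16}).
\end{enumerate}
The proofs use that a hypersurface has two sides and that its stability
operator is scalar. Both features are lost in higher codimension.

Statement (1) has been extended under pointwise assumptions on the Gauss map
\cite{DW,DXY}. In $\R^4$, Zhou \cite{Zh} used parallel two-forms to prove it
for maps $f:\R^2\to\R^2$ whose Jacobian satisfies $J_f>-1$ everywhere or
$J_f<1$ everywhere. He pointed out that this method is tied to four dimensions
and that larger codimension calls for other geometric input.

Colding and Minicozzi \cite{CM20} conjectured that in low dimensions the round
generalized cylinders have the lowest entropies in every codimension. For
surfaces this is statement (3) in $\R^N$. The closest result to ours is due to
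S.~Wang \cite{WS}: an embedded self-shrinker diffeomorphic to $S^2$, with
entropy at most $\Lambda_2+\varepsilon$ for a small universal $\varepsilon$,
is round. That theorem does not reach the cylinder, and it does not treat
noncompact surfaces. The noncompact case is the one needed for a Bernstein
theorem. It is also needed for applications to the flow, since a compact
surface can have noncompact singularity models.

\subsection{Statement of the main result}
A surface has \emph{genus zero} if each of its compact subsurfaces embeds in
$S^2$. We call a self-shrinker \emph{asymptotically conical} if the flow
$\Sigma_t$ extends to $t=0$ as a smooth embedded flow in $\R^N\setminus\{0\}$.
The time zero slice is then a cone. We allow it to be empty, so that compact
self-shrinkers are included.

\begin{theorem}\label{main}
Let $\Sigma\subset\R^N$ be a self-shrinker of genus zero with
$\lambda(\Sigma)\le\Lambda_1$. Then $\Sigma$ is a plane through $0$, or it lies
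in a three-dimensional linear subspace and is the sphere $S^2(2)$ or the
cylinder $S^1(\sqrt2)\times\R$. If $\Sigma$ is asymptotically conical, the
weaker assumption $\lambda(\Sigma)<25/16$ is sufficient.
\end{theorem}

The first statement assumes nothing about the codimension, the curvature, the
Gauss map or the ends.

\begin{cor}\label{cor:graph}
Let $f:\R^2\to\R^k$ be smooth, and suppose that its graph $\Sigma$ is a
self-shrinker. If $\lambda(\Sigma)\le\Lambda_1$, or if $Df$ is bounded and
$\lambda(\Sigma)<25/16$, then $f$ is linear.
\end{cor}

\begin{cor}\label{cor:sphere}
Let $M$ be any smoothly immersed two-sphere in $\R^N$.
\begin{enumerate}
\item We have $\lambda(M)\ge4/e$, with equality only if $M$ is round.
\item If $\lambda(M)\le\Lambda_1$, then the mean curvature flow of $M$ stays
embedded and contracts to a round point. In particular, if $N=4$, then $M$ is
smoothly unknotted.
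\end{enumerate}
\end{cor}

The analytic half of the proof does not use the genus, and gives the following.

\begin{theorem}\label{thm:any}
If a self-shrinker $\Sigma$ of any topology spans a linear subspace of
dimension $d$, then $d\le\frac{136}{25}\lambda(\Sigma)-\frac52$. Every
self-shrinker other than a plane has entropy at least $325/272>1.19$.
\end{theorem}

For closed surfaces, the bound $d\le\frac{27}4\lambda(\Sigma)-3$ is proved in
\cite{WS}.

\begin{Rem}
Two questions are not settled here. We do not know whether the entropy
assumption can be dropped from Corollary \ref{cor:graph}, even for $k=2$. For
non-orientable surfaces and surfaces of positive genus we obtain only Theorem
\ref{thm:any}, not the conjecture of Colding and Minicozzi.
\end{Rem}

Let us explain the method. Linear functions are eigenfunctions of the drift
Laplacian of $\Sigma$ with eigenvalue $1/2$. As in \cite{WS}, we play a bound
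for the multiplicity of this eigenvalue against a bound for the number of small
eigenvalues. The use of the eigenfunction $|\vF|^2-4$ is also taken from there.

Two ingredients are different. The heat trace estimate of \cite{WS} is replaced
by a Lieb--Thirring inequality with the semiclassical constant, which is strong
enough to pass $\Lambda_1$. The multiplicity bound of M.~and
T.~Hoffmann-Ostenhof and Nadirashvili for closed surfaces \cite{HHN} is
extended, in the case we need, to surfaces with any number of conical ends.

\subsection{Plan of the paper}
In \S2 we bound the number of small eigenvalues by the entropy (Theorem
\ref{thm:count}) and deduce Theorem \ref{thm:any}. In \S3 we describe linear
functions at infinity and show that, if a conical self-shrinker of genus zero
spans at least four dimensions, then one of them has at least four nodal
domains (Theorem \ref{thm:four}). Theorem \ref{main} and its corollaries are
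proved in \S3.3.

\section{Small eigenvalues and entropy}
We begin with an inequality for arbitrary surfaces in \S2.1 and specialize to
self-shrinkers in \S2.2. We write $x_\pm=\max(\pm x,0)$.

\subsection{A Lieb--Thirring inequality on surfaces}
The following proof is Stubbe's monotonicity argument \cite{St}. It is based on
the sum rules of Harrell and Stubbe \cite{HS}, in the form given for
submanifolds by El Soufi, Harrell and Ilias \cite{EHI}.

\begin{pro}\label{pro:LT}
Let $D$ be a compact immersed surface in $\R^N$ with smooth, possibly empty,
boundary, and let $W\in C^\infty(D)$. The Dirichlet eigenvalues $E_j$ of
$-\Delta+\frac14|\vH|^2+W$ satisfy
\[
\sum_j (E_j)_-^2\le\frac1{12\pi}\int_D W_-^3 .
\]
\end{pro}

\begin{proof}
For $\tau>0$ put $P_\tau=\tau(-\Delta+\frac14|\vH|^2)+W$. By analytic
perturbation theory its eigenvalues $E_j(\tau)$, and an orthonormal basis of
real eigenfunctions $\phi_j$, can be chosen to depend analytically on $\tau$.
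Then
\[
E_j'=\int_D|\nb\phi_j|^2+\tfrac14|\vH|^2\phi_j^2 .
\]
The components of $\phi_j\vF$ lie in the domain of $P_\tau$. Since
$\Delta\vF=\vH$,
\begin{equation}\label{eq:comm}
(P_\tau-E_j)(\phi_j\vF)=-\tau\,(2\nb\phi_j+\phi_j\vH).
\end{equation}
Let $w_{jk}=|\int_D\phi_j\phi_k\vF|^2=w_{kj}$. We pair \eqref{eq:comm} first
with $\phi_j\vF$, using $\operatorname{div}\vF^{\top}=2+\la\vF,\vH\ra$, and
then with itself, using $\nb\phi_j\perp\vH$. Parseval's identity gives
\[
\sum_k(E_k-E_j)w_{jk}=2\tau,\qquad
\sum_k(E_k-E_j)^2w_{jk}=4\tau^2E_j'.
\]
Multiply these by $E_j^2$ and $E_j$ respectively, add, and sum over the
negative eigenvalues:
\[
2\tau\sum_{E_j<0}\big(E_j^2+2\tau E_jE_j'\big)
=\sum_{E_j<0}\sum_kE_jE_k(E_k-E_j)w_{jk}.
\]
On the right, the terms with $E_k<0$ cancel by antisymmetry, and the others are
nonpositive. Hence the $C^1$ function $\tau\sum_jE_j(\tau)_-^2$ is
nonincreasing. Its value at $\tau=1$ is at most its limit as $\tau\to0$. By the
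semiclassical Weyl law this limit is
\[
\frac1{4\pi^2}\int_D\int_{\R^2}(|\xi|^2+W)_-^2\,d\xi
=\frac1{12\pi}\int_DW_-^3.\qedhere
\]
\end{proof}

\subsection{Self-shrinkers in Euclidean space}
Let $\Sigma$ be a self-shrinker. Put $U=|\vF|^2/4$ and
$\cL=\Delta-\la\nb U,\nb\,\cdot\,\ra$. Equation \eqref{eq:shr} gives
\begin{equation}\label{eq:U}
|\nb U|^2=U-|\vH|^2,\qquad \Delta U=1-|\vH|^2,
\end{equation}
\begin{equation}\label{eq:eig}
\cL\vF=-\tfrac12\vF,\qquad \cL(U-1)=-(U-1).
\end{equation}
If $w$ has compact support and $\phi=e^{-U/2}w$, then by \eqref{eq:U}
\begin{equation}\label{eq:conj}
\int_\Sigma\big(|\nb w|^2+\tfrac12w^2\big)e^{-U}
=\int_\Sigma|\nb\phi|^2+\tfrac14\big(|\vH|^2+U\big)\phi^2 .
\end{equation}
Compactly supported functions are dense in the weighted space
$W^{1,2}(e^{-U})$. As $U$ is proper, \eqref{eq:conj} shows that this space
embeds compactly in $L^2(e^{-U})$. So $-\cL$ has discrete spectrum
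$0=\mu_0<\mu_1\le\mu_2\le\cdots$. Proper self-shrinkers have polynomial area
growth \cite{CZ,DX}. Thus $1$, the components of $\vF$, and $U-1$ belong to
$W^{1,2}(e^{-U})$, and each is an eigenfunction unless it vanishes identically.

The next lemma converts the right side of Proposition \ref{pro:LT} into
Gaussian area.

\begin{lem}\label{lem:area}
Every self-shrinker satisfies
$\displaystyle\int_\Sigma(1-U/8)_+^3\le\frac{51}{25}\int_\Sigma e^{-U}$.
\end{lem}

\begin{proof}
Regard $x=(1-U/8)_+$ and $T=2x^4+\frac1{25}$ as functions of $U\ge0$. Then
$T(0)=\frac{51}{25}$, $T'=-x^3$, $T''=\frac38x^2$, and
\[
(e^UT)''=e^U\Big(\tfrac1{25}-2x^2\big(\tfrac34-x\big)\big(x-\tfrac14\big)\Big).
\]
The maximum of $2x^2(\frac34-x)(x-\frac14)$ is attained at $x=(3+\sqrt3)/8$ and
equals $(9+6\sqrt3)/512<\frac1{25}$. So $e^UT$ is convex. Therefore the
difference quotient $G=(e^UT-T(0))/U$ is nondecreasing, with
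$G(0)=\frac{26}{25}>0$. The function $g=e^{-U}G$ satisfies
\[
g>0,\qquad g+g'\ge0,\qquad (Ug)'=\tfrac{51}{25}e^{-U}-x^3 .
\]
By \eqref{eq:U},
\[
\operatorname{div}\big(g(U)\nb U\big)=(Ug)'-(g+g')|\vH|^2
\le\tfrac{51}{25}e^{-U}-x^3 .
\]
Integrate over the compact set $\{U\le R\}$, where $R$ is a regular value. The
boundary flux is nonnegative because $g>0$. Now let $R\to\infty$.
\end{proof}

\begin{theorem}\label{thm:count}
Let $m$ be the number of eigenvalues of $-\cL$ in $(0,\frac12]$, counted with
multiplicity. Then
\[
\lambda(\Sigma)\ge\frac{25}{272}\,(2m+5).
\]
In particular $\lambda(\Sigma)\ge25/16$ if $m\ge6$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{pro:LT} with $W=U/4-2$ to an exhaustion of $\Sigma$ by
compact domains. By \eqref{eq:conj} and the min-max principle, the eigenvalues
converge to $\mu_j-\frac32$. Hence
\begin{equation}\label{eq:LT}
\sum_j(3-2\mu_j)_+^2\le\frac8{3\pi}\int_\Sigma(1-U/8)_+^3 .
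\end{equation}
Suppose $U\not\equiv1$. Then $1$ is an eigenvalue by \eqref{eq:eig}, so the
left side is at least $9+4m+1$. Since
$\int_\Sigma e^{-U}\le4\pi\lambda(\Sigma)$, Lemma \ref{lem:area} gives
\[
4m+10\le\frac{32}3\cdot\frac{51}{25}\,\lambda(\Sigma),
\]
which is the assertion. If $U\equiv1$, the left side of \eqref{eq:LT} is at
least $4m+9\ge\frac9{10}(4m+10)$. In this case the constant $\frac{51}{25}$ can
be replaced by $e(7/8)^3<\frac9{10}\cdot\frac{51}{25}$, and the same conclusion
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
By \eqref{eq:eig} we have $m\ge d$, which gives the first statement. If $d\ge4$
it gives $\lambda(\Sigma)\ge325/272$. A non-flat self-shrinker in $\R^3$ has
entropy at least $\Lambda_2$ by statement (3) of \S1.1.
\end{proof}

\section{Self-shrinkers of genus zero}
If $\Sigma$ spans four dimensions, the linear functions give $m\ge4$. The aim
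of this section is to find two more eigenvalues.

\subsection{Behavior at infinity}
The first two lemmas are standard; compare \cite{BW17} for hypersurfaces. We
give the arguments to show that the codimension plays no role.

\begin{lem}\label{lem:tan}
Let $M_t$, $t<T$, be a smooth mean curvature flow of properly embedded surfaces
in $\R^N$ with entropy at most $\Lambda<2$. A tangent flow at a point $(y,T)$
is either empty or of the form $\sqrt{-t}\,S$, where $S$ is an embedded
self-shrinker with $\lambda(S)\le\Lambda$. The convergence is smooth and of
multiplicity one.
\end{lem}

\begin{proof}
The tangent flow is generated by an integral varifold $S$ which satisfies
\eqref{eq:shr} weakly and has entropy at most $\Lambda$ \cite{Hu,Wh97}. By
\cite{Wh09}, $S$ and its iterated tangent cones are cycles mod $2$. The link of
a tangent cone of $S$ is a geodesic net. At each point of the net the number of
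edges, with multiplicity, is even and less than $4$. So the link is a disjoint
union of great circles of multiplicity one, and there is only one circle
because $\Lambda<2$. By Allard's theorem \cite{Al}, $S$ is smooth and embedded.
Each component of $S$ has $\int e^{-U}\ge4\pi$ by the monotonicity formula, so
$S$ is connected. Smooth convergence follows from White's local regularity
theorem \cite{Wh05}.
\end{proof}

\begin{lem}\label{lem:cone}
A self-shrinker with $\lambda(\Sigma)\le\Lambda_1$ is a round cylinder or is
asymptotically conical. A self-shrinker with $\lambda(\Sigma)<2$ which is an
entire Lipschitz graph is asymptotically conical.
\end{lem}

\begin{proof}
Consider a tangent flow of $\Sigma_t$ at $(y,0)$, where $y\ne0$. Since
$\Sigma_t$ is invariant under parabolic dilations about the origin, the tangent
flow is invariant under translations in the direction $y$. If it is not empty,
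then by Lemma \ref{lem:tan} it is generated by $\gamma\times\R$, where $\gamma$
is a properly embedded self-shrinking curve. By uniqueness for ordinary
differential equations $\gamma$ is planar. Hence it is a line or a circle
\cite{AL}.

A circle cannot occur for a Lipschitz graph. If it occurs and
$\lambda(\Sigma)\le\Lambda_1$, then Huisken's monotone quantity centered at
$(y,0)$ is constant. So $\Sigma_t$ is a translate of its tangent flow, and
$\Sigma$ is a round cylinder. Otherwise the Gaussian density at every $(y,0)$
with $y\neq0$ is at most one. By \cite{Wh05} the flow then extends smoothly to
$t=0$ away from the origin.
\end{proof}

From now on let $\Sigma$ be asymptotically conical. For $-\delta<t\le0$ the
surface $\Sigma_t$ meets the unit sphere transversally in finitely many closed
curves. We parametrize each of them by a smooth map $\omega(s,t)$, where $s$ is
arclength at $t=0$. The corresponding end of $\Sigma$ is
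\[
\vF=(-t)^{-1/2}\,\omega(s,t),\qquad t<0 .
\]
Adding the circles $\{t=0\}$ we obtain a compact smooth surface $\bS$ with
boundary.

Fix a smooth positive function $\varrho$ on $\Sigma$ which equals $|\vF|$
outside a compact set. If $u=\la\vF,e\ra$ is a linear function, then
$v=u/\varrho$ equals $\la\omega,e\ra$ on the ends and is therefore smooth on
$\bS$. We call its restriction to $\partial\bS$ the \emph{trace} of $u$.

Recall the heat polynomials $P_k(s,t)=\exp(t\partial_s^2)s^k$. For $t<0$ the
polynomial $P_k(\cdot,t)$ is a rescaled Hermite polynomial and has $k$ simple
real zeros. We shall use
\begin{equation}\label{eq:P}
P_2=s^2+2t,\qquad P_3=s^3+6st,\qquad P_4=s^4+12s^2t+12t^2 .
\end{equation}

\begin{lem}\label{lem:trace}
Let $u$ be a linear function which does not vanish identically on $\Sigma$.
Then every zero $s_0$ of its trace has a finite order $k$, and for some $c\ne0$
\begin{equation}\label{eq:exp}
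v(s_0+s,t)=c\,P_k(s,t)+O\big((s^2+|t|)^{(k+1)/2}\big).
\end{equation}
\end{lem}

\begin{proof}
Near the unit sphere, $\Sigma_t$ is parametrized by
$(r,s)\mapsto r\,\omega(s,t/r^2)$, smoothly up to $t=0$. At $t=0$ the metric is
$dr^2+r^2ds^2$. Linear functions solve the heat equation along mean curvature
flow. Thus $\hat u=r\,v(s,t/r^2)$ satisfies
\begin{equation}\label{eq:heat}
\partial_t\hat u=g^{ij}\partial_{ij}\hat u+b^i\partial_i\hat u,
\end{equation}
with coefficients that are smooth up to $t=0$.

We use two unique continuation theorems.
\begin{enumerate}
\item[(a)] Suppose that a solution of a uniformly parabolic equation with
smooth coefficients on $B\times(-\delta,0]$ vanishes at time $0$ to infinite
order in the space variables at a point. Then at time $0$ it vanishes near that
point \cite{Fe,EFV}.
\item[(b)] Consider an end on which $r=|\vF|$ satisfies $|\nb r|=1+O(r^{-4})$
and $\nb^2r^2=2g+O(r^{-2})$. If $\cL u+\frac12u=0$, $\nb u$ is bounded and
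$u=o(r)$, then $u$ vanishes near infinity \cite{Be}.
\end{enumerate}
The geometric conditions in (b) hold here, since the second fundamental form
and $\vF^\perp=-2\vH$ are $O(r^{-1})$. If the trace had a zero of infinite
order, then by (a) it would vanish on a whole boundary circle. By (b) and
elliptic unique continuation we would get $u\equiv0$. So $k$ is finite.

The operator $r\partial_r$ acts on $\hat u$ as $1-2t\partial_t$ acts on $v$.
Evaluating \eqref{eq:heat} at $r=1$ gives
\[
v_t=a\,v_{ss}+\mathcal Rv,\qquad a(s,0)=1,
\]
where $\mathcal R$ is a combination of $1$, $\partial_s$, $t\partial_t$,
$t\partial_t\partial_s$ and $(t\partial_t)^2$ with smooth coefficients. Give
$s-s_0$ weight one and $t$ weight two. Then $\mathcal R$ lowers the weight by
at most one. So the part of lowest weight in the Taylor series of $v$ solves
the heat equation $v_t=v_{ss}$, and is a nonzero multiple of some $P_j$.
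Setting $t=0$ shows that $j=k$.
\end{proof}

\subsection{Nodal domains of linear functions}
A \emph{nodal domain} of $u$ is a component of $\{u\ne0\}\subset\Sigma$. If $u$
is linear and $\Omega$ is a nodal domain, then
$u\,1_\Omega\in W^{1,2}(e^{-U})$. Testing \eqref{eq:eig} with this function
gives
\begin{equation}\label{eq:nod}
\int_\Omega|\nb u|^2e^{-U}=\frac12\int_\Omega u^2e^{-U}.
\end{equation}

\begin{theorem}\label{thm:four}
Let $\Sigma$ be an asymptotically conical self-shrinker of genus zero which
spans at least four dimensions. Then some linear function has at least four
nodal domains on $\Sigma$.
\end{theorem}

For compact $\Sigma$ our argument reduces to that of \cite{HHN}, which produces
a line field on the sphere. Lemma \ref{lem:pencil} below is a version of
Nadirashvili's rotation argument \cite{Na}. Boundary value problems on planar
domains are treated by related methods in \cite{HMN,BH}. Our main task is to
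compute how the line field turns along each end.

\begin{lem}\label{lem:arms}
Let $\Sigma$ be asymptotically conical of genus zero, let $u\not\equiv0$ be
linear, and let $j\in\{2,3\}$. Suppose that $u$ vanishes to order at least $j$
at a point of $\Sigma$, or that its trace has at least $2j-1$ zeros, counted
with multiplicity, on one boundary circle. Then $u$ has at least $j+1$ nodal
domains.
\end{lem}

\begin{proof}
Collapse each boundary circle of $\bS$ to a point. The result is a sphere. We
claim that on this sphere there are $2j$ arcs issuing from one point $o$, and
otherwise disjoint, on which $u$ is alternately positive and negative in cyclic
order.

At an interior zero this holds because the leading Taylor term of $u$ is a
harmonic polynomial of degree at least $j$ \cite{Ch}. On a boundary circle the
number of zeros is even, and so is at least $2j$. Take one arc ending in each
interval between successive distinct zeros. At a zero $s_0$ of order $k$ take
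in addition $k-1$ parabolas $s=s_0+c_i\sqrt{-t}$, with one $c_i$ between each
two successive zeros of $P_k(\cdot,-1)$. By \eqref{eq:exp} the signs of $u$ on
these arcs alternate for small $|t|$. Keeping $2j$ consecutive arcs proves the
claim.

If two of the arcs lie in the same nodal domain, they can be joined in that
domain to form a Jordan curve through $o$. No other nodal domain contains arcs
from both sides of this curve. Hence if the $j$ arcs of one sign all lie in one
nodal domain, the remaining $j$ arcs lie in $j$ different ones. Otherwise there
are at least two nodal domains of each sign, and $4\ge j+1$.
\end{proof}

In the rest of this subsection we argue by contradiction. Let $\Sigma$ be as in
Theorem \ref{thm:four}, and let $\cE$ be a four-dimensional space of
restrictions of linear functions to $\Sigma$. We assume that
\begin{equation}\label{eq:hyp}
\text{every nonzero }u\in\cE\text{ has at most three nodal domains.}
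\end{equation}
By Lemma \ref{lem:arms}, the interior zeros of such a function have order at
most two, and its trace has at most four zeros on each boundary circle.

Let $\cT_+$ be the set of nonzero $u\in\cE$ for which $\{u>0\}$ is
disconnected, and let $\cT_-=-\cT_+$. Each nonzero $u\in\cE$ is orthogonal to
the constants in $L^2(e^{-U})$, so it changes sign. By \eqref{eq:hyp}, the
functions with three nodal domains form the disjoint union $\cT_+\cup\cT_-$.

\begin{lem}\label{lem:pencil}
The sets $\cT_\pm$ are closed in $\cE\setminus\{0\}$. Consequently
$\cT_+\cup\cT_-\cup\{0\}$ contains no two-dimensional subspace.
\end{lem}

\begin{proof}
Let $u_i\in\cT_+$ converge to $u\ne0$, and suppose that $\{u>0\}$ is connected.
Let $\Omega_i$ and $\Omega_i'$ be the two components of $\{u_i>0\}$. Normalize
$u_i1_{\Omega_i}$ to have norm one in $L^2(e^{-U})$. By \eqref{eq:nod} and the
compact embedding, a subsequence converges in $L^2(e^{-U})$ to a nonzero
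function. This limit vanishes almost everywhere on $\{u<0\}$, and $\{u=0\}$ has
measure zero. Hence $\Omega_i$ meets a fixed compact subset of $\{u>0\}$ for
large $i$. After passing to a further subsequence the same is true of
$\Omega_i'$.

Choose a compact connected subset of $\{u>0\}$ containing both of these compact
sets. For large $i$ the function $u_i$ is positive on it, so
$\Omega_i=\Omega_i'$. This contradiction proves the first statement. The second
follows because a punctured plane is connected and invariant under
$u\mapsto-u$.
\end{proof}

The next lemma is the four-vertex property of the asymptotic cone.

\begin{lem}\label{lem:vertex}
Each boundary circle $\Gamma$ contains at least four points at each of which
the trace of some nonzero $u\in\cE$ vanishes to order four.
\end{lem}

\begin{proof}
For $a,b,c\in\Gamma$, not necessarily distinct, consider the functions in $\cE$
whose trace vanishes at $a,b,c$ with the corresponding multiplicities. They
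form a nonzero subspace, and it is a line by Lemmas \ref{lem:arms} and
\ref{lem:pencil}. The trace of a generator has exactly four zeros on $\Gamma$,
since their number is even. Denote the fourth zero by $Z(a,b,c)$.

The map $Z:\Gamma^3\to\Gamma$ has closed graph. Indeed, normalized generators
subconverge smoothly, and by Rolle's theorem the limits of their zeros are
zeros of the limit, with multiplicity. So $Z$ is continuous. It is symmetric,
and therefore has the same degree $\ell$ in each variable. By its definition,
\[
Z\big(a,b,Z(a,b,c)\big)=c .
\]
Taking degrees in $c$ and in $a$ gives $\ell^2=1$ and $\ell+\ell^2=0$. Thus
$\ell=-1$, and $a\mapsto Z(a,a,a)$ has degree $-3$. A circle map of degree $-3$
has at least four fixed points, and these are the required points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Assume \eqref{eq:hyp}.

\emph{Step 1: a line field on $\bS$.} For $p\in\bS$ let $\cE_p$ consist of the
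$u\in\cE$ for which $v=u/\varrho$ satisfies $v(p)=0$ and $dv(p)=0$. At a
boundary point this means that the trace vanishes to order at least three, by
\eqref{eq:P} and \eqref{eq:exp}. The space $\cE_p$ is defined by three linear
conditions. By Lemmas \ref{lem:arms} and \ref{lem:pencil} it is a line for
every $p$, and so it depends smoothly on $p$. Let $u_p$ be its unit generator
that lies in $\cT_+$. By Lemma \ref{lem:pencil} this choice is continuous,
hence smooth.

Let $q_p$ be the Hessian of $v^p=u_p/\varrho$ at its critical point $p$. This
is a smooth field of quadratic forms on $\bS$. At an interior point, $q_p\ne0$
because the zero has order exactly two. By \eqref{eq:eig} it is trace free for
the induced metric, so $\det q_p<0$. At a boundary point,
\[
q_p=2\alpha\,ds\,dt+\beta\,dt^2,\qquad
\alpha=v^p_{st}(p),\quad\beta=v^p_{tt}(p).
\]
The trace of $u_p$ vanishes at $p$ to order three or four. From \eqref{eq:P}
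and \eqref{eq:exp} we read off
\begin{equation}\label{eq:ab}
\alpha=v^p_{sss}(p),\qquad\text{and}\qquad
\beta=v^p_{ssss}(p)\ne0\ \text{ whenever }\alpha=0 .
\end{equation}
Thus $q\ne0$ and $\det q\le0$ on all of $\bS$. Choose a smooth metric on $\bS$
which equals $ds^2+dt^2$ near the boundary. With respect to it, $q$ has two
distinct eigenvalues everywhere. The eigenspaces of the larger one form a
continuous line field $L$ on $\bS$.

\emph{Step 2: the turning of $L$ along a boundary circle.} Orient $\bS$, and
let $\Gamma$ be a boundary circle. Choose the direction of $s$ so that
$(\partial_s,-\partial_t)$ is a positive frame. Since $-\partial_t$ points
inward, this is the boundary orientation of $\Gamma$.

We claim that $\alpha'=\beta$ at every zero of $\alpha$ on $\Gamma$. Let
$\dot v$ be the derivative of $v^p$ as $p$ moves along $\Gamma$.
Differentiating the identities $\partial_s^jv^p(p)=0$ gives
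\[
\partial_s^j\dot v(p)=-\partial_s^{j+1}v^p(p),\qquad j=0,1,2 .
\]
At a zero of $\alpha$ the right sides vanish. Then $\varrho\dot v\in\cE_p$, so
$\dot v$ is a multiple of $v^p$ and $\dot v_{sss}(p)=0$. By \eqref{eq:ab},
\[
\alpha'=v^p_{ssss}(p)+\dot v_{sss}(p)=\beta,
\]
as claimed. In particular the number $n_\Gamma$ of zeros of $\alpha$ on
$\Gamma$ is finite. By Lemma \ref{lem:vertex} we have $n_\Gamma\ge4$.

The claim says that the closed curve $\beta+2i\alpha$ in
$\mathbb C\setminus\{0\}$ crosses the real axis transversally and always
counterclockwise. So its argument increases by $\pi n_\Gamma$ along $\Gamma$.
In the frame $(\partial_s,-\partial_t)$ the entries of $q$ are $q_{11}=0$,
$q_{12}=-\alpha$ and $q_{22}=\beta$. The angle $\vartheta$ from $\partial_s$ to
$L$ therefore satisfies
\[
2\vartheta=\arg\big(q_{11}-q_{22}+2iq_{12}\big)=\pi+\arg(\beta+2i\alpha).
\]
Hence $\vartheta$ increases by $\pi n_\Gamma/2\ge2\pi$ along $\Gamma$.

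\emph{Step 3: conclusion.} Let $b\ge0$ be the number of boundary circles. The
line field $L$ has no singularities. By the Poincar\'e--Hopf theorem, its total
turning relative to the boundary tangent is
\[
-2\pi\chi(\bS)=2\pi(b-2).
\]
By Step 2 this turning is at least $2\pi b$. This contradiction shows that
\eqref{eq:hyp} is false.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Since $\Lambda_1<25/16$, by Lemma \ref{lem:cone} it suffices to treat the case
in which $\Sigma$ is asymptotically conical and $\lambda(\Sigma)<25/16$.

Suppose that $\Sigma$ spans at least four dimensions. By Theorem
\ref{thm:four}, some linear function $u$ has four distinct nodal domains
$\Omega_1,\dots,\Omega_4$. Courant's argument now gives $\mu_2<\frac12$.
Indeed, some nonzero combination $w$ of $u1_{\Omega_1}$, $u1_{\Omega_2}$,
$u1_{\Omega_3}$ is orthogonal to the first two eigenfunctions. By
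\eqref{eq:nod} its Rayleigh quotient is $\frac12$. If $\mu_2\ge\frac12$, then
$w$ would be an eigenfunction vanishing on $\Omega_4$, contrary to unique
continuation.

Thus $0<\mu_1\le\mu_2<\frac12$, while $\frac12$ has multiplicity at least four
by \eqref{eq:eig}. So $m\ge6$, and Theorem \ref{thm:count} gives
$\lambda(\Sigma)\ge25/16$, a contradiction.

Hence $\Sigma$ lies in a three-dimensional linear subspace. It is properly
embedded because $\lambda(\Sigma)<2$. Since it has genus zero, any two loops in
it have intersection number zero mod $2$. Brendle's theorem \cite{Br} states
that such a self-shrinker in $\R^3$ is a plane, a round sphere or a round
cylinder. Equation \eqref{eq:shr} determines the radii and shows that the plane
contains $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
An entire graph is properly embedded and diffeomorphic to $\R^2$. Apply Theorem
\ref{main}, using Lemma \ref{lem:cone} in the second case.
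\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
We may assume $\lambda(M)\le\Lambda_1$. The flow $M_t$ has entropy less than
$2$, so it stays embedded up to its first singular time $T$. Take a tangent
flow at a singular point $(y,T)$. By Lemma \ref{lem:tan} it is generated by a
self-shrinker $S$ with $\lambda(S)\le\lambda(M)$. The convergence is smooth and
of multiplicity one. So every compact subsurface of $S$ embeds in $S^2$, and
Theorem \ref{main} applies.

By \cite{Wh05}, $S$ is not a plane. If $S$ were a cylinder, equality would hold
in the monotonicity formula and $M$ would itself be a cylinder. So $S$ is a
round sphere, and $\lambda(M)\ge4/e$. If equality holds here, the monotonicity
formula shows in the same way that $M$ is round.

Finally, $M_t$ is connected, so along a sequence of times tending to $T$ the
whole rescaled surface converges smoothly to a round sphere. In particular, at
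some time $\vH$ is nowhere zero and the second fundamental form satisfies
$|A|^2\le\frac23|\vH|^2$. By the theorem of Andrews and Baker \cite{AB}, such a
surface contracts to a round point. The flow provides a smooth isotopy from $M$
to a round sphere.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} U.~Abresch and J.~Langer, \emph{The normalized curve shortening
flow and homothetic solutions}, J. Differential Geom. 23 (1986).
\bibitem{Al} W.~K.~Allard, \emph{On the first variation of a varifold}, Ann. of
Math. 95 (1972).
\bibitem{AB} B.~Andrews and C.~Baker, \emph{Mean curvature flow of pinched
submanifolds to spheres}, J. Differential Geom. 85 (2010).
\bibitem{BH} P.~B\'erard and B.~Helffer, \emph{Upper bounds on eigenvalue
multiplicities for surfaces of genus $0$ revisited}, preprint, 2022.
\bibitem{Be} J.~Bernstein, \emph{Asymptotic structure of almost eigenfunctions
of drift Laplacians on conical ends}, Amer. J. Math. 142 (2020).
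\bibitem{BW16} J.~Bernstein and L.~Wang, \emph{A sharp lower bound for the
entropy of closed hypersurfaces up to dimension six}, Invent. Math. 206 (2016).
\bibitem{BW17} J.~Bernstein and L.~Wang, \emph{A topological property of
asymptotically conical self-shrinkers of small entropy}, Duke Math. J. 166
(2017).
\bibitem{Br} S.~Brendle, \emph{Embedded self-similar shrinkers of genus $0$},
Ann. of Math. 183 (2016).
\bibitem{Ch} S.~Y.~Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math.
Helv. 51 (1976).
\bibitem{CZ} X.~Cheng and D.~Zhou, \emph{Volume estimate about shrinkers},
Proc. Amer. Math. Soc. 141 (2013).
\bibitem{CIMW} T.~H.~Colding, T.~Ilmanen, W.~P.~Minicozzi II and B.~White,
\emph{The round sphere minimizes entropy among closed self-shrinkers},
J. Differential Geom. 95 (2013).
\bibitem{CM12} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Generic mean
curvature flow I: generic singularities}, Ann. of Math. 175 (2012).
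\bibitem{CM20} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Complexity of
parabolic systems}, Publ. Math. IH\'ES 132 (2020).
\bibitem{DW} Q.~Ding and Z.~Wang, \emph{On the self-shrinking systems in
arbitrary codimensional spaces}, preprint, 2010.
\bibitem{DX} Q.~Ding and Y.~L.~Xin, \emph{Volume growth, eigenvalue and
compactness for self-shrinkers}, Asian J. Math. 17 (2013).
\bibitem{DXY} Q.~Ding, Y.~L.~Xin and L.~Yang, \emph{The rigidity theorems of
self shrinkers via Gauss maps}, Adv. Math. 303 (2016).
\bibitem{EHI} A.~El Soufi, E.~M.~Harrell II and S.~Ilias, \emph{Universal
inequalities for the eigenvalues of Laplace and Schr\"odinger operators on
submanifolds}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem{EFV} L.~Escauriaza, F.~J.~Fern\'andez and S.~Vessella, \emph{Doubling
properties of caloric functions}, Appl. Anal. 85 (2006).
\bibitem{Fe} F.~J.~Fern\'andez, \emph{Unique continuation for parabolic
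operators II}, Comm. Partial Differential Equations 28 (2003).
\bibitem{HS} E.~M.~Harrell II and J.~Stubbe, \emph{On trace identities and
universal eigenvalue estimates for some partial differential operators}, Trans.
Amer. Math. Soc. 349 (1997).
\bibitem{HHN} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and N.~Nadirashvili,
\emph{On the multiplicity of eigenvalues of the Laplacian on surfaces}, Ann.
Global Anal. Geom. 17 (1999).
\bibitem{HMN} T.~Hoffmann-Ostenhof, P.~W.~Michor and N.~Nadirashvili,
\emph{Bounds on the multiplicity of eigenvalues for fixed membranes}, Geom.
Funct. Anal. 9 (1999).
\bibitem{Hu} G.~Huisken, \emph{Asymptotic behavior for singularities of the
mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Na} N.~Nadirashvili, \emph{Multiple eigenvalues of the Laplace
operator}, Math. USSR Sb. 61 (1988).
\bibitem{St} J.~Stubbe, \emph{Universal monotonicity of eigenvalue moments and
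sharp Lieb--Thirring inequalities}, J. Eur. Math. Soc. 12 (2010).
\bibitem{WL} L.~Wang, \emph{A Bernstein type theorem for self-similar
shrinkers}, Geom. Dedicata 151 (2011).
\bibitem{WS} S.~Wang, \emph{Entropy rigidity for self-shrinking two-spheres in
arbitrary codimension}, arXiv:2612.04083.
\bibitem{Wh97} B.~White, \emph{Stratification of minimal surfaces, mean
curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem{Wh05} B.~White, \emph{A local regularity theorem for mean curvature
flow}, Ann. of Math. 161 (2005).
\bibitem{Wh09} B.~White, \emph{Currents and flat chains associated to
varifolds, with an application to mean curvature flow}, Duke Math. J. 148
(2009).
\bibitem{Zh} H.~Zhou, \emph{A Bernstein type result for graphical
self-shrinkers in $\R^4$}, arXiv:1504.06831.
\end{thebibliography}

\end{document}
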